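# Polynomial rank bounds and polynomial-time identity testing for depth-4 circuits with bounded top and bottom fan-in

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $T_1+\dots+T_k=0$ be a simple and minimal identity over a field of characteristic zero, where each $T_i$ is a product of polynomials of degree at most $\delta$. We prove that the factors have transcendence degree $O(\delta^3k^{17})$, regardless of the number of factors or variables. This proves the rank conjecture of Beecken, Mittmann and Saxena in characteristic zero. It gives a deterministic polynomial-time black-box identity test for $\Sigma^k\Pi\Sigma\Pi^\delta$ circuits for all constants $k$ and $\delta$. Such tests were previously known when $k\le3$ or $\delta\le2$. Both results extend to unbounded top fan-in, provided the $T_i$ have bounded transcendence degree. The proof uses logarithmic vector fields and no Sylvester–Gallai theorem.

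## 1. Introduction

A $\Sigma^k\Pi\Sigma\Pi^\delta$ circuit is an expression
$$T_1+\dots+T_k,\qquad T_i=\prod_l g_{il},$$
where the $g_{il}$ are nonzero polynomials of degree at most $\delta$ in $x_1,\dots,x_n$. It is an *identity* if the sum is zero. It is *simple* if $\gcd(T_1,\dots,T_k)=1$, and *minimal* if no nonempty proper subsum is zero. Its *rank* is the transcendence degree of the set of all $g_{il}$.

A rank bound for simple minimal identities yields a black-box polynomial identity test (PIT) [KSh, BMS]. Beecken, Mittmann and Saxena [BMS, Conjecture 28] conjectured that in characteristic zero the rank is at most $\mathrm{poly}(k,\delta)$. Gupta [Gup] proposed nonlinear Sylvester–Gallai conjectures as a route to polynomial-time PIT for this class.

### Previous results

| Case | Result | Source |
|---|---|---|
| $\delta=1$ | rank $O(k^2)$ over $\mathbb R$ | Saxena–Seshadhri [SS], after [DS, KSar] |
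| $\delta=1$, $T_i$ of bounded transcendence degree | polynomial-time PIT | Agrawal–Saha–Saptharishi–Saxena [ASSS] |
| $k=3$, $\delta=2$ | constant rank | Peleg–Shpilka [PS] |
| $k=3$, any $\delta$ | rank bounded in terms of $\delta$ | Garg–Oliveira–Sengupta [GOS] |
| any $k$, $\delta=2$ | rank bounded in terms of $k$ | Garg–Oliveira–Sengupta–Shalmon–Shpilka [GOSSS] |
| any $k,\delta$, size $s$ | PIT in time $s^{O(\delta^2k\log s)}$ | Dutta–Dwivedi–Saxena [DDS] |

For PIT with $k=3$ in arbitrary characteristic, see [GW]. To our knowledge, neither a constant rank bound nor a polynomial-time test was known for any pair with $k\ge4$ and $\delta\ge3$.

### New results

For integers $q,\delta\ge1$ put
$$R(q,\delta)=2^{43}\,\delta^3q^{17}.$$

**Theorem 1 (rank bound).** Let $T_1+\dots+T_k=0$ be a simple minimal $\Sigma^k\Pi\Sigma\Pi^\delta$ identity in characteristic zero. Suppose $\operatorname{trdeg}(T_1,\dots,T_k)\le q$, which always holds for $q=k-1$. Then its rank is less than $R=R(q,\delta)$. The linear span of the factors has dimension at most $\binom{R+\delta}{\delta}$.

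**Theorem 2 (identity testing).** Given $n,q,\delta\ge1$ and $s\ge2$, one can construct deterministically, in time $(ns)^{O(\delta^4q^{17})}$, a set $H\subset\mathbb Q^n$ with the following property over every field of characteristic zero.

Let $T_1,\dots,T_k$ be products of polynomials of degree at most $\delta$, with at most $s$ distinct nonconstant factors in total, and with $\operatorname{trdeg}(T_1,\dots,T_k)\le q$. Let $P$ be any polynomial. If $P(T_1,\dots,T_k)$ is nonzero and has degree at most $s$, then it is nonzero at some point of $H$.

In particular, $\Sigma^k\Pi\Sigma\Pi^\delta$ circuits have polynomial-time black-box PIT for all constants $k,\delta$.

Both theorems follow from a statement about logarithmic forms. We write $df$ for the gradient of $f$, as a row vector.

**Theorem 3.** Let $f_1,\dots,f_M\in\mathbb C[x_1,\dots,x_n]$ be pairwise non-proportional irreducible polynomials of degree at most $\delta$. Let $a_1,\dots,a_M\in\mathbb C^m$ be column vectors. Suppose the $m\times n$ matrix
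$$\omega=\sum_j a_j\,\frac{df_j}{f_j}$$
has rank at most $q$ over $\mathbb C(x)$. Then
$$\operatorname{trdeg}\{f_j:\ a_j\text{ is not in the column space of }\omega\}<R(q,\delta).$$

We have not optimized the exponents, and for $\delta=1$ the bound of [SS] is better. For $k\ge3$ the rank can be $(k-1)\delta$: take $T_i=x_{i1}\cdots x_{i\delta}$ for $i<k$, and let $T_k=-\sum_{i<k}T_i$ be a single factor.

Theorem 1 is false in positive characteristic, already for $\delta=1$ [KSax]. We do not address the positive-characteristic part of the conjecture in [BMS], nor Gupta's conjectures for configurations that do not come from identities.

### Outline of the proof of Theorem 3

Call a 1-form *ruled* if the lines through a general point along which it vanishes form a cone of small codimension. The row space of $\omega$ has dimension at most $q$. So all its ruled forms vanish together along a family of lines of small codimension. If the transcendence degree is large, a general line of this family crosses the hypersurfaces $f_j=0$ at many distinct points.

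Along this line we consider the vector fields tangent to all the hypersurfaces, filtered by degree. We prove two statements.

1. Every form that annihilates the fields of low degree is ruled. The degree bound enters here, because it takes only $\delta$ equations to put a line through a given point of a degree-$\delta$ hypersurface inside that hypersurface.
2. Some form in the row space of $\omega$ annihilates the fields of low degree but does not vanish along the line.

Together these contradict the choice of the line.

Several ingredients have precedents. Logarithmic vector fields are due to Saito [Sai]. Pereira and Yuzvinsky [PY] used foliations to study the case $k=3$, $\delta=1$. Lemma 4 was suggested by Landsberg's work on osculating lines [Lan]. The parameter count in Proposition 8 is that of Tsen's theorem. The degree count in Proposition 9 is a relative of the Wronskian argument in [BM].

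We use the following standard results:

- the Jacobian criterion for algebraic independence;
- the affine dimension theorem and Noether normalization;
- the holomorphic Frobenius theorem;
- Grothendieck's theorem that every vector bundle on $\mathbb P^1$ is a direct sum of line bundles.

## 2. Theorem 3 implies Theorems 1 and 2

The coefficients involved generate a finitely generated field, which embeds in $\mathbb C$. Gcds, linear dependence and algebraic dependence are unaffected by field extension. So we work over $\mathbb C$.

As in [BMS], we use the following fact. A homomorphism from a finitely generated $\mathbb C$-domain to a polynomial ring is injective if it preserves transcendence degree. This holds because the quotient by a nonzero prime has smaller dimension.

### Proof of Theorem 1

Factor $T_i=c_i\prod_jf_j^{m_{ij}}$ into irreducibles, where each $f_j$ occurs in some $T_i$. Put $a_j=(m_{ij})_i$. The rows of $\omega$ are $dT_i/T_i$, so $\omega$ has rank at most $q$.

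Suppose $a_j=\omega v$ for some $j$ and some $v\in\mathbb C(x)^n$. Then the derivation $\sum_lv_l\,\partial/\partial x_l$ sends each $T_i$ to $m_{ij}T_i$. Applying it repeatedly to the identity gives
$$\sum_i m_{ij}^{\,\nu}\,T_i=0\qquad\text{for all }\nu\ge0 .$$
By Vandermonde, the terms with any given value of $m_{ij}$ sum to zero. Minimality forces $m_{1j}=\dots=m_{kj}$, contradicting simplicity.

So no $a_j$ lies in the column space, and Theorem 3 gives $r:=\operatorname{trdeg}\{f_j\}<R$. All the $g_{il}$ lie in $\mathbb C[f_1,\dots,f_M]$, which proves the rank bound.

A general affine substitution in $r$ variables preserves the transcendence degree of this algebra, so it is injective on it. It maps the $g_{il}$ into a space of dimension $\binom{r+\delta}{\delta}$. ∎

### Proof of Theorem 2

We follow the reduction of [KSh, BMS]. Expanding $P$ into monomials, we may assume that the polynomial is a sum $\sum_iT_i$ of nonzero terms. Let $f_1,\dots,f_M$ be the distinct irreducible factors of the terms, so $M\le\delta s$.

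Put $R=R(q+1,\delta)$. If $n\le R$, take $H=\{0,\dots,s\}^n$. Otherwise consider substitutions
$$\varphi:\ x\mapsto u_0+z_1u_1+\dots+z_Ru_R,\qquad u_l\in\mathbb Q^n .$$
Call $\varphi$ *good* if the following quantities are all nonzero:

- the top homogeneous part of each $f_j$, evaluated at $u_1$;
- the resultant in $t$ of $f_i(u_0+tu_1)$ and $f_j(u_0+tu_1)$, for all $i\ne j$;
- the determinant $\det\big(df_{j_\alpha}(u_0)\,u_\beta\big)_{\alpha,\beta=1}^{l}$, for every algebraically independent family $f_{j_1},\dots,f_{j_l}$ with $l\le R$.

Let $\varphi$ be good. By the first condition, every nonconstant factor of $\varphi f_j$ stays nonconstant on the $z_1$-axis. By the second, the $\varphi f_j$ are therefore pairwise coprime. By the third, $\varphi$ preserves the independence of any $l\le R$ of the $f_j$.

*A good $\varphi$ preserves nonzeroness.* Suppose $\sum_i\varphi T_i=0$, and partition the terms into minimal vanishing subsums. Fix a block $I$. Divide its terms $T_i$ by their gcd to obtain $T_i'$, and let $S$ be the set of those $f_j$ that divide some $T_i'$.

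The identity $\sum_{i\in I}\varphi T_i'=0$ is minimal, and it is simple by coprimality. Its terms have transcendence degree at most $q+1$. By Theorem 1, $\operatorname{trdeg}\varphi(S)<R$. The third condition now gives $\operatorname{trdeg}S=\operatorname{trdeg}\varphi(S)$, so $\varphi$ is injective on $\mathbb C[S]$. Hence $\sum_{i\in I}T_i=0$. This holds for every block, so $\sum_iT_i=0$.

*Finding a good $\varphi$.* Goodness is the nonvanishing of at most $G=3(\delta s+1)^R$ nonzero polynomials, each of degree at most $\delta R$, in the $n'=n(R+1)$ entries of $u$. The resultants are nonzero polynomials because a general line misses $\{f_i=f_j=0\}$.

Consider the points of $\mathbb N^{n'}$ with coordinate sum at most $\delta R$. There are $L\le(n'+1)^{\delta R}$ of them, and no nonzero polynomial of degree at most $\delta R$ vanishes on all of them. Interpolate a curve $u(\xi)$ of degree less than $L$ through them. One of the values $\xi=0,1,\dots,G\delta RL$ then gives a good $\varphi$.

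Let $H$ be the union, over these $\xi$, of the images of the grid $\{0,\dots,s\}^R$. Its size and the bit complexity of its construction are $(ns)^{O(\delta R)}$. ∎

## 3. Lines along which a form vanishes

Let $K$ be an algebraic closure of $\mathbb C(x)$. The derivations $\partial_i=\partial/\partial x_i$ extend uniquely to $K$. They commute, and their common kernel is $\mathbb C$.

A *vector field* is a column $v\in K^n$, and a *form* is a row $\eta\in K^n$. Write
$$\partial_v=\sum_iv_i\partial_i,\qquad [v,w]=\partial_vw-\partial_wv .$$
Let $\nabla y$ be the Jacobian matrix of a vector field $y$, so that $(\nabla y)v=\partial_vy$.

Let $Y=(Y_1,\dots,Y_n)$ be new variables. Let $D=\sum_iY_i\partial_i$ be the derivation of $K[Y]$ in which the $\partial_i$ act on coefficients, so $DY_i=0$. For a form $\eta$, define
$$Z(\eta)=\{y\in K^n:\ D^\nu(\eta Y)\text{ vanishes at }Y=y\text{ for all }\nu\ge0\}.$$
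This is a Zariski-closed cone over $K$, contained in $\ker\eta$. Viewing elements of $K$ as algebraic functions, Taylor's formula gives
$$\eta\big(x+t\,y(x)\big)\,y(x)=\sum_{\nu\ge0}\frac{t^\nu}{\nu!}\,D^\nu(\eta Y)\Big|_{Y=y}.\tag{1}$$
So $y\in Z(\eta)$ means that $\eta$ vanishes along the line through $x$ with direction $y(x)$.

We use Noether normalization in the following form.

**(N)** If $Z\subset K^n$ is a closed cone of dimension $d$, there is a surjective linear map $K^n\to K^d$ with coefficients in $\mathbb C$ whose restriction to $Z$ is finite.

Indeed, a Zariski-general linear map works, and complex matrices are Zariski dense among matrices over $K$.

**Lemma 4.** Let $\mathfrak F\subset K^n$ be a subspace closed under brackets, and let $\eta$ be a form annihilating it. If $(\nabla y)^\nu y\in\mathfrak F$ for all $\nu\ge0$, then $y\in Z(\eta)$.

*Proof.* Realize $y$, $\eta$ and a basis of $\mathfrak F$ by holomorphic functions on a small ball, on which the basis is pointwise independent. By the Frobenius theorem, after shrinking the ball, there is a holomorphic submersion $u$ with $\ker du=\mathfrak F$.

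Put $g(x,t)=u(x+ty(x))$. Its derivative in $x$ is $g_x=du(x+ty)\,(I+t\nabla y)$. Hence
$$g_t=du(x+ty)\,y=g_x\sum_{\nu\ge0}(-t)^\nu(\nabla y)^\nu y .$$
Suppose $g\equiv u(x)\pmod{t^l}$, which is true for $l=1$. Then $g_x\equiv du(x)\pmod{t^l}$. Since $du(x)$ annihilates every $(\nabla y)^\nu y$, we get $g_t\equiv0\pmod{t^l}$. Thus $g\equiv u(x)\pmod{t^{l+1}}$.

By induction $g=u(x)$, so $du(x+ty)\,y=0$. At every point $\eta$ is a combination of the rows of $du$. Therefore the left side of (1) vanishes. ∎

## 4. Proof of Theorem 3

### 4.1 Set-up

Let $A\subset\mathbb C^m$ be the space of constant vectors in the column space of $\omega$. Replace $\mathbb C^m$ by $\mathbb C^m/A$, and discard the $f_j$ with $a_j\in A$. This does not increase the rank. If no $f_j$ remains, there is nothing to prove. Otherwise the new $\omega$ has a pole, so it is nonzero.

We may therefore assume that $\omega$ has rank exactly $q\ge1$ and that

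**(∗)** every $a_j$ is nonzero, and the column space of $\omega$ contains no nonzero constant vector.

Let $r=\operatorname{trdeg}(f_1,\dots,f_M)$, and put
$$\kappa=2\cdot24^4\,\delta q^8,\qquad \rho=2\delta\kappa,\qquad c=q\rho .$$
We have $8c\kappa=64\cdot24^8\,\delta^3q^{17}<R(q,\delta)$. So it suffices to derive a contradiction from the assumption
$$r\ge8c\kappa .\tag{2}$$

Call a form $\eta$ *ruled* if $\dim Z(\eta)\ge n-\rho$. Let $E$ be the row space of $\omega$ over $K$.

### 4.2 A family of lines

**Lemma 5.** After a linear change of the variables over $\mathbb C$, there is a vector field $b$ such that:

- (a) $\eta b=0$ for every ruled $\eta\in E$;
- (b) $b_n=1$, and at most $c$ coordinates of $b$ lie outside $\mathbb C$;
- (c) $\partial_bb=0$;
- (d) the polynomial $\prod_jf_j(x+tb)\in K[t]$ has at least $r-c$ distinct roots.

*Proof.* Choose at most $q$ ruled forms $\eta_i\in E$ that span all the ruled forms in $E$. The cone $Z=\bigcap_iZ(\eta_i)$ has dimension $d\ge n-c$. Also $d\ge1$, since $n\ge r>c$. Every point of $Z$ satisfies (a).

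By (N), we may assume that projection to the last $d$ coordinates is finite on $Z$. Let $Z'$ be a $d$-dimensional irreducible component of $Z$. Let $\mathcal B$ be the set of $b\in Z'$ whose last $d$ coordinates lie in $\mathbb C$ and with $b_n\ne0$. It is the preimage of a dense set under the finite surjection $Z'\to K^d$, so it is dense in $Z'$.

*Every $b\in\mathcal B$ satisfies (c).* This is a standard argument about differential ideals; compare [Sei]. Let $\mathfrak a\subset K[Y]$ be generated by all the $D^\nu(\eta_iY)$ and by $Y_l-b_l$ for $l>n-d$. Then $D\mathfrak a\subset\mathfrak a$, and $b$ is an isolated zero of $\mathfrak a$.

Fix any index $l$ and put $g=Y_l-b_l$. By the Nullstellensatz there are $\nu\ge1$ and $h\in K[Y]$ with $h(b)\neq0$ and $hg^\nu\in\mathfrak a$. Therefore
$$0=D^\nu(hg^\nu)(b)=\nu!\,h(b)\,\big((Dg)(b)\big)^\nu .$$
Since $(Dg)(b)=-\partial_bb_l$, this proves (c).

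*Some $b\in\mathcal B$ satisfies (d).* By the Jacobian criterion, the $K$-linear map $\ell(y)=(\partial_yf_j/f_j)_j$ has rank $r$. If $b$ fails (d), we can write
$$f_j(x+tb)=f_j(x)\prod_{i=1}^{r-c-1}(1+\alpha_it)^{n_{ji}},\qquad \alpha_i\in K,\quad n_{ji}\in\{0,\dots,\delta\}.$$
Comparing coefficients of $t$ shows that $\ell(b)$ lies in the column space of the matrix $(n_{ji})$.

There are finitely many such matrices. The preimage under $\ell$ of each column space has codimension at least $c+1$. Finitely many such subspaces cannot cover a dense subset of $Z'$.

Choose $b\in\mathcal B$ satisfying (d), and divide it by the constant $b_n$. ∎

Fix this $b$. We will construct a ruled form $\eta\in E$ with $\eta b\ne0$, contradicting (a).

### 4.3 Coordinates along the lines

Let $K_0\subset K$ be the kernel of $\partial_b$. It is an algebraically closed field, and it contains the coordinates of $b$.

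Choose $\gamma\in\mathbb C$ so that $\tau=x_n-\gamma$ satisfies $\det(I-\tau\nabla b)\ne0$. Put $z=x-\tau b$. Then $\partial_b\tau=1$ and $\partial_bz=0$, so
$$x=z+\tau b,\qquad z,b\in K_0^n,\qquad z_n=\gamma .$$

For any vector field $v$ we have $\partial_vz=(I-\tau\nabla b)v-(\partial_v\tau)b$. So if $\partial_v$ kills $z_1,\dots,z_{n-1}$ and $\tau$, then $v=0$. These $n$ elements therefore form a transcendence basis of $K$. Since $\tau$ is transcendental over $K_0$, the field $K_0$ is the algebraic closure of $\mathbb C(z_1,\dots,z_{n-1})$.

From now on we work in the rational function field
$$F=K_0(\tau),\qquad \mathbb C(x)\subset F\subset K .$$
The *coordinate derivations* $\partial/\partial z_l$ (for $l<n$) and $\partial/\partial\tau=\partial_b$ preserve $K_0[\tau]$. They do not increase degrees in $\tau$.

Let $B=(\partial b_i/\partial z_l)_{i,l<n}$. It has entries in $K_0$ and at most $c$ nonzero rows. The chain rule gives
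$$\frac{\partial}{\partial z_l}=\sum_{i<n}(I+\tau B)_{il}\,\partial_i,\qquad \partial_n=\frac{\partial}{\partial\tau}-\sum_{i<n}b_i\,\partial_i .$$
Put $J=\det(I+\tau B)\in K_0[\tau]$. Then $J(0)=1$, and every minor of $I+\tau B$, including $J$, has degree at most $c$. Cramer's rule gives:

**(C)** Each $J\partial_i$ is a combination of the coordinate derivations, with coefficients in $K_0[\tau]$ of degree at most $c$.

In particular, each $\partial_i$ preserves $F$.

Consider the projective line $\mathbb P^1$ over $K_0$ with coordinate $\tau$. For a point $p$, write $\mathcal O_p\subset F$ for its local ring and $\mathfrak m_p$ for the maximal ideal. We regard each $f_j=f_j(z+\tau b)$ as an element of $K_0[\tau]$.

- A point is *bad* if it is $\infty$ or a root of $J$.
- A point is *marked* if it is not bad and is a root of some $f_j$.

Let $N$ be the number of marked points. The polynomial $f_j(x+tb)$ is obtained from $f_j\in K_0[\tau]$ by replacing $\tau$ with $\tau+t$. So Lemma 5(d) and (2) give
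$$N\ge r-2c\ge6c\kappa .\tag{3}$$

**Lemma 6.** At a marked point $p$, exactly one $f_j$ vanishes, and it vanishes to order one.

*Proof.* Put $X=z+pb\in K_0^n$, and let $\varepsilon_l$ be the $l$-th unit vector. For $l<n$,
$$\frac{\partial X}{\partial z_l}=\Big(\varepsilon_l+p\,\frac{\partial b}{\partial z_l}\Big)+\frac{\partial p}{\partial z_l}\,b .$$
The vectors in parentheses have last coordinate $0$, and they are independent because $J(p)\ne0$. Since $b_n=1$, the vectors $\partial X/\partial z_l$ together with $b$ form a basis of $K_0^n$.

It follows that the coordinates of $X$ have transcendence degree $n-1$. The polynomials in $\mathbb C[x]$ that vanish at $X$ thus form a prime ideal of height one, generated by a single irreducible polynomial. So exactly one $f_j$ vanishes at $X$, and $df_j(X)\ne0$.

Differentiating $f_j(X)=0$ shows that $df_j(X)$ annihilates each $\partial X/\partial z_l$. Hence $df_j(X)\,b\ne0$. This is the value of $\partial f_j/\partial\tau$ at $p$. ∎

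For a marked point $p$, we write $f_p$ for this polynomial and $a_p$ for its vector.

### 4.4 Logarithmic vector fields

We describe a vector bundle $\mathcal M$ on $\mathbb P^1$ by its stalks inside its generic fibre, which is an $F$-vector space. The twist $\mathcal M(h)$ is obtained by multiplying the stalk at $\infty$ by $\tau^h$. Put
$$\mathcal M[h]=\text{the }F\text{-span of }H^0(\mathcal M(h)).$$
These spaces increase with $h$.

Define $\mathcal V\subset F^n$ by
$$\mathcal V_p=J^2\,\mathcal O_p^n\quad(p\ne\infty),\qquad \mathcal V_\infty=\tau^{-c}\,\mathcal O_\infty^n .$$
Then $\mathcal V\cong\mathcal O(-Q)^n$, where $Q=c+2\deg J\le3c$. For $v\in\mathcal V_p$ we claim:

**(V1)** $\partial_v\mathcal O_p\subset\mathcal O_p$.

**(V2)** If $p$ is bad, then $\operatorname{ord}_p(\partial_vg)\ge\operatorname{ord}_p(g)$ for all $g\in F$.

By (C), $\partial_v$ is an $\mathcal O_p$-combination of the coordinate derivations. At $\infty$, these derivations do not lower the order. At a finite point they preserve $\mathcal O_p$, so they lower the order by at most one. At a root of $J$, the coefficients lie in $J\mathcal O_p\subset\mathfrak m_p$, which compensates for this loss. This proves both claims.

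Applying (V2) at bad points and (V1) elsewhere gives
$$v\in H^0(\mathcal V(h)),\ \ w\in H^0(\mathcal V(h'))\quad\Longrightarrow\quad\partial_vw\in H^0(\mathcal V(h+h')).\tag{4}$$

Define the bundle $\mathcal T\subset\mathcal V$ of logarithmic vector fields by
$$\mathcal T_p=\{v\in\mathcal O_p^n:\ \partial_vf_p\in\mathfrak m_p\}$$
at marked points, and by $\mathcal T_p=\mathcal V_p$ elsewhere. It has colength $N$ in $\mathcal V$.

By Lemma 6, $f_p$ generates $\mathfrak m_p$. So the condition at a marked point says that $\partial_v$ preserves $\mathfrak m_p$. This condition is closed under brackets. With (4) and the Leibniz rule, we get
$$\big[\mathcal T[h],\mathcal T[h']\big]\subset\mathcal T[h+h']\qquad(h,h'\ge0).\tag{5}$$

For $v\in\mathcal T_p$, every $\partial_vf_j/f_j$ lies in $\mathcal O_p$. This follows from (V2) at bad points, and from (V1) and Lemma 6 at the other points. Hence $\omega$ defines a map of bundles
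$$\omega:\ \mathcal T\longrightarrow\mathcal O^m.\tag{6}$$

**Lemma 7 (a gap in the degrees).** Let $\mathcal M\subset\mathcal V$ be a subsheaf of colength at most $\Delta$. Let $a\ge2Q$ and $\sigma\ge1$ be integers with $\sigma^2a\ge2\Delta$. Then $\mathcal M[h]=\mathcal M[h+a]$ for some $h$ with $a\le h\le2\sigma a$.

*Proof.* Put $u=\sigma a-Q+1$, so that $u>\sigma a/2$. Each coordinate of a section of $\mathcal V(\sigma a)$ ranges over a $K_0$-space of dimension $u$. Therefore
$$\dim_{K_0}H^0(\mathcal M(\sigma a))\ge nu-\Delta .$$
Let $n'=\dim_F\mathcal M[\sigma a]$. Projection onto a suitable set of $n'$ coordinates is injective on $\mathcal M[\sigma a]$, so the left side is at most $n'u$. Thus $n-n'\le\Delta/u<\sigma$.

It follows that the $\sigma$ inclusions
$$\mathcal M[\sigma a]\subset\mathcal M[(\sigma+1)a]\subset\dots\subset\mathcal M[2\sigma a]$$
cannot all be strict. ∎

We now fix the remaining parameters:
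$$e=\lceil N/\kappa\rceil,\qquad \sigma_1=2\cdot24^2\,\delta q^4,\qquad \sigma_2=24q^2,\qquad \lambda=2\sigma_1e,\qquad \mu=2\sigma_2\lambda .$$
By (3), we have $\mu\ge\lambda\ge e\ge6c\ge2Q$ and $N\le\kappa e<2N$. Direct substitution gives
$$\sigma_1^2e=2\delta\kappa e\ge2\delta N,\qquad \sigma_2^2\lambda=2\kappa e\ge2N,\qquad 3q^2\mu=\tfrac12\kappa e<N.\tag{7}$$

### 4.5 Forms that annihilate the fields of low degree are ruled

**Proposition 8.** Every form $\eta$ that annihilates $\mathcal T[\mu]$ is ruled.

*Proof.*

**Step 1: a subspace closed under brackets.** Apply Lemma 7 to $\mathcal T$, with $a=\lambda$ and $\sigma=\sigma_2$. We obtain $h$ with $\lambda\le h\le\mu$ and
$$U:=\mathcal T[h]=\mathcal T[h+\lambda].$$
Let
$$\mathfrak F=\{v\in U:\ [v,U]\subset U\}$$
be the space of Cauchy characteristics of $U$. It is an $F$-subspace, because $[gv,w]=g[v,w]-(\partial_wg)v$. It is closed under brackets by the Jacobi identity, and so is its $K$-span. By (5),
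$$\mathcal T[\lambda]\subset\mathfrak F\subset\mathcal T[\mu].$$
In particular, $\eta$ annihilates $\mathfrak F$.

**Step 2: fields whose lines lie in the hypersurfaces.** Let $\Gamma$ be the set of $y\in H^0(\mathcal V(e))$ such that
$$f_p(x+ty)\in\mathfrak m_p[t]\qquad\text{for every marked point }p.\tag{8}$$
The constant term in $t$ lies in $\mathfrak m_p$ automatically. So (8) imposes at most $\delta$ homogeneous equations on $y$ at each marked point. Hence $\Gamma$ is a closed cone over $K_0$, and
$$\dim\Gamma\ge n(e-Q+1)-\delta N.\tag{9}$$

**Step 3: $\Gamma\subset Z(\eta)$.** Fix $y\in\Gamma$. Define $\mathcal L\subset\mathcal V$ by
$$\mathcal L_p=\{v\in\mathcal O_p^n:\ df_p(x+ty)\,v\in\mathfrak m_p[t]\}$$
at marked points, and by $\mathcal L_p=\mathcal V_p$ elsewhere. Here $df_p(x+ty)$ is the gradient of $f_p$ evaluated at $x+ty$.

This gradient has degree less than $\delta$ in $t$, so $\mathcal L$ has colength at most $\delta N$. Setting $t=0$ shows that $\mathcal L\subset\mathcal T$. Differentiating (8) in $t$ shows that $y\in H^0(\mathcal L(e))$.

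We claim that for every $h'$,
$$(\nabla y)\,H^0(\mathcal L(h'))\subset H^0(\mathcal L(h'+e)).\tag{10}$$
Let $v\in H^0(\mathcal L(h'))$. By (4), $(\nabla y)v=\partial_vy$ is a section of $\mathcal V(h'+e)$. It remains to check the condition at a marked point $p$.

By (8), we can write $f_p(x+ty)=f_p\cdot g$ with $g\in\mathcal O_p[t]$. Apply $\partial_v$, treating $t$ as a constant:
$$df_p(x+ty)\,(v+t\,\partial_vy)=(\partial_vf_p)\,g+f_p\,\partial_vg .$$
The right side lies in $\mathfrak m_p[t]$, by (V1) and because $v\in\mathcal T_p$. The term $df_p(x+ty)\,v$ also lies in $\mathfrak m_p[t]$. Subtracting it and dividing by $t$ gives $\partial_vy\in\mathcal L_p$. This proves (10).

Now apply Lemma 7 to $\mathcal L$, with $a=e$ and $\sigma=\sigma_1$. We obtain $h'$ with $e\le h'\le\lambda$ and $\mathcal L[h']=\mathcal L[h'+e]$. This space contains $y$, and by (10) it is invariant under the $F$-linear map $\nabla y$. Hence
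$$(\nabla y)^\nu y\in\mathcal L[h']\subset\mathcal T[\lambda]\subset\mathfrak F\qquad\text{for all }\nu\ge0 .$$
Lemma 4, applied to the $K$-span of $\mathfrak F$, gives $y\in Z(\eta)$.

**Step 4: counting dimensions.** Let $d=\dim Z(\eta)$. By (N), there is a linear map $\pi:K^n\to K^d$ with complex coefficients that has finite fibres on $Z(\eta)$. It maps $H^0(\mathcal V(e))$, linearly over $K_0$, into a $K_0$-space of dimension $d(e-Q+1)$.

By Step 3, $\pi$ has finite fibres on $\Gamma$. Since $K_0$ is algebraically closed, it follows that $\dim\Gamma\le d(e-Q+1)$. Comparing with (9),
$$n-d\le\frac{\delta N}{e-Q+1}\le\frac{2\delta N}{e}\le2\delta\kappa=\rho .$$
So $\eta$ is ruled. ∎

### 4.6 A form that annihilates the fields of low degree but not $b$

**Proposition 9.** There is a form $\eta\in E$ that annihilates $\mathcal T[\mu]$ and satisfies $\eta b\ne0$.

*Proof.* Let $\mathcal S=\omega(\mathcal T)\subset\mathcal O^m$ be the image sheaf of (6). It is torsion-free of rank $q$, so
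$$\mathcal S\cong\mathcal O(-d_1)\oplus\dots\oplus\mathcal O(-d_q).$$
We first show that some $d_i$ exceeds $\mu$. In Steps 1–3, suppose to the contrary that all $d_i\le\mu$. Then $\mathcal S(\mu)$ is generated by its global sections.

**Step 1: differentiating the left kernel.** Define spaces of row vectors by
$$C_{-1}=0,\qquad C_0=\{w\in F^m:\ w\omega=0\},$$
$$C_{i+1}=C_i+\operatorname{span}_F\{\partial_lw:\ w\in C_i,\ 1\le l\le n\}\qquad(i\ge0).$$
The chain increases strictly until it reaches a space $C_\infty$ that is stable under all the $\partial_l$.

The reduced echelon basis of $C_\infty$ is constant. Indeed, the derivatives of its vectors lie in $C_\infty$ and vanish in every pivot position, so they are zero. If $C_\infty\ne F^m$, some nonzero constant column is therefore annihilated by $C_0$. That column lies in the column space of $\omega$, contrary to (∗). Since $\dim C_0=m-q$, we conclude that $C_q=F^m$.

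Next we show that for $v\in F^n$,
$$\omega v=0\quad\Longrightarrow\quad\partial_vC_i\subset C_i\ \text{ for all }i.\tag{11}$$
The rows of $\omega$ are closed forms. So the $l$-th column of $\partial_v\omega$ is $(\partial_l\omega)v=-\omega\,\partial_lv$. For $w\in C_0$ this gives $(\partial_vw)\,\omega=-w\,\partial_v\omega=0$, which is the case $i=0$. The inductive step follows from
$$\partial_v\partial_lw=\partial_l\partial_vw-\partial_{\partial_lv}\,w .$$

By (11), for each $i\ge0$ there is a well-defined $F$-bilinear map
$$\beta_i:\ \omega F^n\times C_i/C_{i-1}\longrightarrow C_{i+1}/C_i,\qquad(\omega v,\,w)\mapsto\partial_vw .$$
Its values span $C_{i+1}/C_i$.

**Step 2: a bundle of degree $-N$.** Define a bundle of row vectors $\mathcal W\subset\mathcal O^m$ by
$$\mathcal W_p=\{w\in\mathcal O_p^m:\ wa_p\in\mathfrak m_p\}$$
at marked points, and by $\mathcal W_p=\mathcal O_p^m$ elsewhere. Since every $a_p$ is nonzero, $\deg\mathcal W=-N$. Since the $a_p$ are constant, $\partial_v\mathcal W_p\subset\mathcal W_p$ for all $v\in\mathcal T_p$.

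For $0\le i\le q$, let
$$\mathcal G_i=(\mathcal W\cap C_i)/(\mathcal W\cap C_{i-1}).$$
This is a vector bundle with generic fibre $C_i/C_{i-1}$, and $\sum_i\deg\mathcal G_i=-N$.

Every element of $\mathcal S_p$ is $\omega v$ for some $v\in\mathcal T_p$. Hence at every point $p$,
$$\beta_i\big(\mathcal S_p\times(\mathcal G_i)_p\big)\subset(\mathcal G_{i+1})_p\qquad(0\le i<q).\tag{12}$$

**Step 3: lower bounds on the degrees.** Let $p$ be marked and let $w\in\mathcal O_p^m\cap C_0$. Then
$$0=w\,\omega\,b=\sum_j(wa_j)\,\frac{\partial f_j/\partial\tau}{f_j}.$$
By Lemma 6, the fraction belonging to $f_p$ has a simple pole at $p$, and the other fractions are regular there. So $wa_p\in\mathfrak m_p$.

It follows that $\mathcal G_0=\mathcal O^m\cap C_0$. This is the kernel of the map $\mathcal O^m\to\mathcal S^\vee$ dual to the inclusion $\mathcal S\subset\mathcal O^m$. The image of that map has full rank in $\mathcal S^\vee$, so
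$$\deg\mathcal G_0\ge-\deg\mathcal S^\vee\ge-q\mu .$$
Each line bundle summand of $\mathcal G_0\subset\mathcal O^m$ has degree at most $0$, and therefore at least $-q\mu$. Thus $\mathcal G_0(q\mu)$ is generated by global sections.

By (12) and bilinearity, $\beta_i$ maps $H^0(\mathcal S(\mu))\times H^0(\mathcal G_i(h))$ into $H^0(\mathcal G_{i+1}(h+\mu))$. By induction on $i$, the global sections of $\mathcal G_i((q+i)\mu)$ span its generic fibre. The determinant of this bundle then has a nonzero section, so
$$\deg\mathcal G_i\ge-(q+i)\mu\operatorname{rk}\mathcal G_i\ge-2q\mu\operatorname{rk}\mathcal G_i .$$
The ranks of $\mathcal G_1,\dots,\mathcal G_q$ add up to $q$. Summing the degrees gives
$$N\le q\mu+2q^2\mu\le3q^2\mu,$$
which contradicts (7).

**Step 4: the form.** We have shown that $\mathcal S$ has a summand $\mathcal O(-d)$ with $d>\mu$. Consider the composite
$$\mathcal T\xrightarrow{\ \omega\ }\mathcal S\longrightarrow\mathcal O(-d).$$
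On generic fibres it is a nonzero form $\eta$ in the row space of $\omega$. It annihilates $\mathcal T[\mu]$, because $H^0(\mathcal O(\mu-d))=0$.

Suppose $\eta b=0$. At a marked point, $\partial_bf_p$ is a unit by Lemma 6, so $\mathcal V_p=\mathcal T_p+\mathcal O_p\,b$. At every other point, $\mathcal V_p=\mathcal T_p$. So $\eta$ extends to a nonzero map
$$\mathcal O(-Q)^n\cong\mathcal V\longrightarrow\mathcal O(-d).$$
No such map exists, since $d>\mu\ge Q$. Hence $\eta b\ne0$. ∎

### 4.7 Conclusion

Let $\eta\in E$ be the form given by Proposition 9. By Proposition 8 it is ruled, so Lemma 5(a) gives $\eta b=0$. This contradicts Proposition 9.

Assumption (2) is therefore false, and $r<8c\kappa<R(q,\delta)$. This proves Theorem 3, and with it Theorems 1 and 2. ∎
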